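\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{invariant}[theorem]{Invariant}
\DeclareMathOperator{\cost}{\texttt{cost}}
\DeclareMathOperator{\opt}{\texttt{opt}}
\DeclareMathOperator{\sep}{\texttt{sep}}
\DeclareMathOperator{\cut}{\texttt{cut}}
\DeclareMathOperator{\val}{\texttt{val}}
\DeclareMathOperator{\out}{\texttt{out}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde O}
\newcommand{\eps}{\epsilon}

\title{Fully Dynamic $k$-Median with Ratio $1+2/e+\eps$\\ in $\tilde O(k)$ Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a fully dynamic $(1+2/e+\eps)$-approximation for $k$-median in general metric spaces with $\tO(k)$ amortized update time and $O(k)$ query time. The ratio equals the best one known for static polynomial-time algorithms, and the update time is optimal up to polylogarithmic factors. Earlier algorithms with this update time guarantee only an unspecified constant ratio. Our algorithm may keep a center after the corresponding point has been deleted. If every center must be a current point, we obtain the ratio $2+4/e+\eps<3.48$ within the same time bounds.
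\end{abstract}

\section{Introduction}

In the metric $k$-median problem we are given a finite set $U$ of points in a metric space, and we look for a set $X$ of at most $k$ \emph{centers} with small $\cost_U(X):=\sum_{x\in U}d(x,X)$. We write $\opt(U)$ for the least cost of $k$ centers chosen from $U$. A long line of work on the static problem has brought the approximation ratio down to $2+\eps$ \cite{CGLSS25,BGH26} and, very recently, to $\alpha+\eps$ \cite{OAI26}, where
\[
\alpha:=1+2/e\approx1.736 .
\]

The dynamic problem has been studied with a focus on speed. Henzinger and Kale \cite{HK20} obtained $\tO(k^2)$ update time. Bhattacharya, Costa, Lattanzi and Parotsidis \cite{BCLP23} lowered this to $\tO(k)$ with $\tO(k^2)$ query time, proved that $\tilde\Omega(k)$ update time is necessary, and asked for $\tO(k)$ update and query time together. After progress in \cite{BCGLP24}, this was achieved by Bhattacharya, Costa and Farokhnejad \cite{BCF25}, and Fan \cite{Fan26} made the bounds worst-case. All these $\tO(k)$-time algorithms lose an unspecified constant factor. For $k$-center, in contrast, $\tO(k)$ update time is compatible with essentially the best static ratio \cite{BEF23}. We ask whether the same holds for $k$-median.

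Our model is as follows. The set $U$ is initially empty and undergoes at most $n$ \emph{updates}, each inserting or deleting a point. The updates do not depend on our random bits. Distances can be read in constant time, and nonzero distances lie in $[1,\Delta]$. A \emph{query} asks for at most $k$ centers, whose cost is compared with $\opt(U)$. The answer is \emph{proper} if its centers belong to the current set $U$. An \emph{improper} answer may use any point that has been inserted so far. Improper solutions also appear in \cite{BCGLP24,BCF25}, and the two notions coincide if there are no deletions.

\paragraph{Our Contributions.} We show that near-optimal update time costs nothing in the approximation ratio.\footnote{$\tO(\cdot)$ hides factors polylogarithmic in $n\Delta$, whose exponent may depend on $\eps$. We work on a real RAM. ``With high probability'' (w.h.p.) means with probability $1-1/\mathrm{poly}(n)$.}

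\begin{theorem}\label{thm:main}
For every constant $\eps>0$ there is a fully dynamic algorithm that, w.h.p., maintains an improper $(1+2/e+\eps)$-approximate $k$-median solution with $\tO(k)$ amortized update time and $O(k)$ query time.
\end{theorem}

\begin{corollary}\label{cor:proper}
A proper $(2+4/e+\eps)$-approximate solution can be maintained within the same bounds.
\end{corollary}

The update time matches the lower bound of \cite{BCLP23}, which holds for every constant ratio and without deletions. A ratio below $\alpha$ in Theorem~\ref{thm:main} would improve on the best static polynomial-time algorithm. The constant $\alpha$ is the hardness threshold for $k$-median with specified candidate facilities \cite{OAI26}, although it is not known to be the threshold when centers are chosen among the clients \cite{AL24}. Unlike \cite{BCF25,Fan26}, we do not bound the number of centers that change per update, and we treat neither adaptive adversaries nor $k$-means.

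\paragraph{Our Techniques.} Running a static algorithm on a sample of $\tO(k)$ points has two drawbacks. It takes $\Omega(k^2)$ time per solution. It also loses a factor of two, since the best center of a cluster is rarely sampled. We therefore sample only the clients and keep all points as candidate centers.

Suppose that $\ell$ centers, and no more, can be removed from an optimal solution at negligible cost. Then we have $\ell$ spare centers, and all but $O(\ell)$ clusters are tight and isolated. Arguments of this kind appear in \cite{LS16,FLNS21,CGLSS25,BCF25}. We combine this observation with three steps.

First, we cut the metric space into $O(\log n)$ \emph{bands}, using random thresholds on a Lipschitz function $\varphi$ that resembles the radii of Mettu and Plaxton \cite{MP03}. The bands interact only through the budget of $k$ centers. A band of dense clusters has many candidate centers, but it needs to be rebuilt only rarely.

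Second, each band keeps a \emph{menu} of solutions for different budgets. The tight clusters are hashed into $\tO(\ell)$ buckets, in the spirit of color coding \cite{AYZ95}, and this leaves a linear program with only $\tO(\ell)$ rows. One inserted point can be a much better center than all earlier ones, so we solve the program while its columns arrive. Related incremental solvers appear in \cite{CP22,BKS23}. For constant $\ell$ we add the guessing of leaders and radii from \cite{CGKLL19}.

Third, we round the chosen fractional solutions in time nearly quadratic in their size. The process of opening facilities and erasing their neighbors is due to Byrka et al.\ \cite{BGH26}. Distance-dependent erasure probabilities, and a potential whose coefficient depends on time and surviving mass, are ideas from \cite{OAI26}, where the ratio $\alpha$ was first obtained. We need a running time that is not stated there, so we give our own erasure rule and a self-contained analysis. Quadratic-time rounding for facility location, where the number of facilities is not constrained, was recently given in \cite{HMM26}.

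\section{Preliminaries}

Let $B(x,r)$ be the closed ball of radius $r$ around $x$. For $s\in X$ let $\sep_X(s):=d(s,X\setminus\{s\})$. A \emph{fractional solution} places a \emph{mass} $y_f\ge0$ on each facility $f$, and every client pays the average distance to its nearest unit of mass. We use three known results.

\begin{theorem}[\cite{BCLP23}, Section 3 and Appendix B]\label{thm:layers}
With $\tO(k)$ amortized update time one can maintain a partition of $U$ into $O(\log n)$ layers, each divided into $\tO(k)$ parts. The last layer consists of singletons. Every other layer $i$ is created with some number $n_i$ of points, only loses points until it is replaced, and has parts of diameter at most a known value $2\nu_i$. W.h.p., $\sum_i\nu_in_i=O(\opt(U))$ at all times. The total size of all created layers is $\tO(1)$ per update.
\end{theorem}

In \cite{BCLP23} the sum is bounded with the current layer sizes. These are $\Omega(n_i)$ by the rule that triggers a rebuild.

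\begin{theorem}[\cite{BCF25}]\label{thm:backbone}
W.h.p., one can maintain an $O(1)$-approximate $k$-median solution $S$ with $\tO(k)$ amortized update time and $\tO(1)$ amortized changes to $S$.
\end{theorem}

\begin{theorem}[\cite{OAI26}, see Section 2.2 there]\label{thm:oai}
For every $\eps>0$ there are a constant $c$ and a polynomial-time algorithm that, given a rational metric with specified clients and facilities and a budget $k'$, opens at most $k'+c$ facilities. Their cost is at most $\alpha+\eps$ times that of the best fractional solution of mass $k'$.
\end{theorem}

We apply Theorem~\ref{thm:oai} only to inputs of polylogarithmic size. The next lemma, proved in Appendix~\ref{app:tools}, adds group sampling in the style of \cite{Chen09} to Theorem~\ref{thm:layers}.

\begin{lemma}\label{lem:Q}
With $\tO(k)$ amortized update time we can maintain, for each $x\in U$, a representative in the same part as $x$. W.h.p., the multiset $Q$ of representatives occupies $\tO(k)$ distinct points, undergoes $\tO(1)$ amortized insertions and deletions per update, and satisfies $|\cost_Q(X)-\cost_U(X)|\le\eps\opt(U)$ at all times for all sets $X$ of at most $k$ points inserted so far.
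\end{lemma}

We call the elements of $Q$ \emph{units}, and an insertion or deletion of a unit a \emph{change}. Every update causes at least one change. The \emph{cluster} of $s\in X$ consists of the units whose nearest center in $X$ is $s$, with ties broken in a fixed way.

\section{Our Algorithm}

We fix a small $\eps>0$, a power of two $W\ge\max\{64,e^{1/\eps}\}$, and $\ell_0:=16(c+2)$ with $c$ from Theorem~\ref{thm:oai}. The constants $c_0,c_1,c_2$ depend on $\eps$ and come from the analysis. Finally, $L:=C\log(n\Delta)$, where $C$ is sufficiently large in terms of all other constants. The constant in $O(\eps)$ is absolute. Any other $O(\cdot)$ may depend on $\eps$, but not on $C$.

\subsection{Two Subroutines}

The first subroutine rounds a fractional solution. It is analyzed in Appendix~\ref{app:round}.

\begin{lemma}\label{lem:round}
Consider a metric space with an open facility $*$ and $m$ \emph{pieces} of mass $g$, where $1/g$ is an integer. Suppose that no location holds $1/g$ pieces and that no piece is at $*$. For $\delta\in(0,1)$, we can choose in time $\tO(m^2/\delta)$, w.h.p., a random set $X$ of pieces such that
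\[
\E\,(|X|-gm)_+\le\delta gm+O\big(\sqrt{m/\delta}\big),
\]
and, for every point $j$, $\E\,d(j,X\cup\{*\})$ is at most $\alpha+g$ times the fractional cost of $j$. Here $*$ has mass one.
\end{lemma}

The second subroutine, analyzed in Appendix~\ref{app:tools}, works on a matrix whose columns arrive one at a time. Row $i$ has a \emph{penalty} $\pi_i\in[0,P]$ and entries $a_{if}\in[0,\infty]$. A set $X$ of columns costs $\sum_i\min\{\pi_i,\min_{f\in X}a_{if}\}$. A fractional solution consists of values $0\le x_{if}\le y_f$ with $\sum_fx_{if}\le1$, and it costs $\sum_i\big(\sum_fa_{if}x_{if}+\pi_i(1-\sum_fx_{if})\big)$.

\begin{lemma}\label{lem:lp}
Let the matrix have $p$ rows, and fix an integer $K$, a target $V$, and $\eta>0$ with $1/\eta$ an integer. There is a process with total time $O(\eta^{-2}p(K+\#\text{columns}+1))$ that has halted whenever some set of at most $K$ arrived columns costs at most $V$. On halting, it returns a fractional solution with $\sum_fy_f\le K$ and cost at most $V+5\eta pP$, all of whose values are multiples of $\eta^2$.
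\end{lemma}

We always have $p=\tO(\ell)$ and $P=\tO(\Gamma/\ell)$ for the parameters $\Gamma,\ell$ introduced below. So we can fix $1/\eta=\tO(1)$ such that $\eta\le\eps$ and the additive error is at most $\Gamma/L$.

\subsection{Our Dynamic Algorithm}

We maintain $Q$ and $S$. For every pair of powers of two $\Gamma\le2n\Delta$ and $\ell\le k$, we run $O(\log n)$ independent \emph{instances} of the procedure below. The value $\Gamma$ is a guess for $\opt(U)$, and $\ell$ is a guess for the number of spare centers. Let
\[
\lambda:=\eps\Gamma/(2\ell),\qquad \Lambda:=200\ell_0\Gamma/\ell .
\]
A center $s\in S$ is \emph{cheap} if its cluster size times $\sep_S(s)$ is less than $\lambda/4$. An instance is \emph{active} if $\cost_Q(S)\le c_0\Gamma$ and at most $c_1\ell$ centers are cheap. An inactive instance only records the updates. Algorithm~\ref{alg:update} shows the overall procedure.

\begin{algorithm}[tbh]
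\caption{\texttt{Update}}\label{alg:update}
\begin{algorithmic}[1]
\STATE Update $Q$ and $S$
\FOR{each active instance}
\STATE If some band is due, rebuild the lowest due band and then all higher bands, in order
\STATE Pass to each band the points inserted since its rebuild that it has not yet seen
\STATE If a band was rebuilt or a menu has changed, assemble a new solution
\STATE Offer the current solution $Y$, together with a value $\val$
\ENDFOR
\end{algorithmic}
\end{algorithm}

{\bf Nets and bands:} Let $D_b:=\Lambda W^{b-b^*}$, where $b^*=O(\log n)$ is the least integer with $D_1\le\Lambda/n$. A \emph{scale} is a number $D=\Lambda2^{-i}$ in $[D_0,\Lambda]$. For each scale we keep a set $N_D$ of \emph{sites}. To \emph{refresh} $N_D$, we first drop each site $v$ for which $B(v,D)$ holds fewer than $\Lambda/(2D)$ units. Then, while some point $v$ of $Q$ has $d(v,N_D)>4D$ and at least $\Lambda/D$ units in $B(v,D)$, we add it. Define
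\[
\varphi(x):=\min_D\big(d(x,N_D)+5D\big),\qquad d^\varphi(x,X):=\min\{\varphi(x),d(x,X)\}.
\]
Both functions are $1$-Lipschitz in $x$, and $\varphi>\Lambda/n$.

Each instance draws a \emph{shift} $\xi\in[0,1)$ uniformly at random and sets $\theta_b:=D_{b+1}W^\xi$. For $0\le b\le b^*$, \emph{band} $b$ is the set of points with $\theta_{b-1}<\varphi\le\theta_b$. On this band we have $D_b<\varphi\le D_{b+2}$. Band $b$ is \emph{due} if it has never been built, or if more than $\tau_b:=\Gamma/(LD_b)$ changes have occurred since its last rebuild. A rebuild of band $b$ begins by refreshing the nets with $D_{b+1}<D\le D_{b+2}$. Band $0$ also refreshes all smaller scales. This schedule does not depend on $\xi$, and it gives the following.

\begin{invariant}\label{inv}
After Line 3, each net $N_D$ has seen $O(\Gamma/(LD))$ changes since its last refresh. The function $\min\{\varphi,5D_{b+2}\}$, and hence band $b$, does not change between rebuilds of band $b$.
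\end{invariant}

{\bf The rebuild subroutine:} A rebuild of band $b$ records $S_b:=S$ and the multiset $P_b$ of units in the band. It uses the parameters
\[
w:=\frac{64\Lambda}{D_b},\qquad R:=\frac{\lambda}{100w},\qquad t:=\frac{\lambda}{8D_{b+2}},\qquad \gamma:=\frac{\eps^2tR}{2},\qquad \rho:=\frac{D_b}{L}.
\]
Note that $R=\Theta(D_b)$ with $R\le\eps D_b/1000$, that $t\le w$ are both $\Theta(\lambda/D_b)$, and that $\rho\le\eps R/4$. For $s\in S_b$ let $C_s:=P_b\cap B(s,R)$ and $w_s:=|C_s|$. We call $s$ \emph{good} if
\begin{center}
(G1) $\sep_{S_b}(s)>10R$, \quad (G2) $B(s,R)$ holds at most $w$ units of $Q$,\\[2pt]
(G3) $w_s\ge t$, \quad (G4) $\sum_{j\in C_s}d(j,s)\le\gamma$.
\end{center}
Let $G_b$ be the set of good centers. Their sets $C_s$ are \emph{cells}, and the other units of $P_b$ are \emph{loose}. If more than $L\Gamma/D_b$ units are loose, the menu of the band stays empty.

A point of $U$ is a \emph{hub} if its layer has $2\nu_i>\rho/2$, or if its representative is farther than $\rho/2$ from $S_b$. Every point inserted after the rebuild also becomes a hub, and hubs are not discarded when they are deleted. Thus every current point is a hub or lies within $\rho$ of $S_b$.

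For $s\in G_b$ let $\kappa_s:=\min_x\sum_{j\in C_s}d(j,x)$, and let $\hat s$ attain the minimum. Here $x$ ranges over $s$, the hubs, and the points whose representative lay in $B(s,R)$ at the rebuild. These include all current points within $\eps R$ of $s$. By (G3) and (G4),
\begin{equation}\label{eq:refine}
\kappa_s\le\gamma,\qquad d(s,\hat s)\le2\gamma/t=\eps^2R .
\end{equation}

The set $F_b$ of \emph{facilities} consists of $G_b$, together with those hubs and centers of $S_b$ that are at distance at least $\eps R/2$ from $G_b$. For $X\subseteq F_b$ define
\[
\psi_b(X):=\sum_{s\in G_b}w_s\,d^\varphi(s,X)+\sum_{j\text{ loose}}d^\varphi(j,X).
\]
We say that $X$ \emph{closes} the centers in $G_b\setminus X$. We draw $\ell L^8$ independent uniform \emph{samples} from the loose units, each of weight $\omega:=\#\text{loose}/(\ell L^8)$. Replacing the second sum by its sample estimate defines $\tilde\psi_b$. The terms of that sum lie in $[0,D_{b+2}]$. So Hoeffding's inequality and a union bound give, w.h.p.,
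\begin{equation}\label{eq:sample}
|\tilde\psi_b(X)-\psi_b(X)|\le\Gamma/L\qquad\text{whenever }|X\oplus G_b|\le\ell L^2 .
\end{equation}

{\bf The matrix of a band:} We hash $G_b$ uniformly into $\ell L^{18}$ \emph{buckets}, of which $p_b$ are nonempty. A facility is \emph{accessible} from $s\in G_b$ if it is a hub or one of the $\ell L^2$ centers of $S_b$ nearest to $s$. The rows of the matrix are the samples and the nonempty buckets. Its columns are the facilities and one \emph{keep column} for each nonempty bucket. For a sample $j$ and a bucket $\beta$ we set
\[
a_{jf}:=\omega\, d(j,f),\quad \pi_j:=\omega\,\varphi(j),\quad a_{\beta f}:=\min_{s\in\beta:\ f\text{ accessible from }s}w_s\,d(s,f),\quad \pi_\beta:=\min_{s\in\beta}w_s\,\varphi(s).
\]
The keep column of $\beta$ has entry $0$ in row $\beta$ and $\infty$ elsewhere.

A fractional solution for the matrix translates into one for $\tilde\psi_b$. Start with mass one on each good center and add $y_f$ at each facility $f$. For each portion of row $\beta$ that goes to a facility or to the penalty, remove the same mass from the center that attains the corresponding minimum. The cost does not increase. If $\sum y\le K$, the resulting mass is at most $|G_b|-p_b+K$, because row $\beta$ removes all of its unit except what its keep column covers.

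{\bf The menu when $\ell\ge\ell_0$:} We run Lemma~\ref{lem:lp} for every multiple $K\le p_b+\ell L$ of $\lceil\ell/L\rceil$ and every multiple $V\le4\Gamma$ of $\Gamma/L$. Each new hub in $F_b$ arrives as a column. When a process halts, its translated solution enters the menu with \emph{mass} $|G_b|-p_b+K$ and \emph{value} $V$.

{\bf The menu when $\ell<\ell_0$:} Now the menu holds integral solutions. A \emph{pattern} consists of:
\begin{itemize}
\item $K\le c_2\ell$ \emph{slots}, and a set $Z$ of at most $c_2\ell$ nonempty buckets, each mapped to a slot or to ``default'';
\item optionally, for each slot $\iota$, a sample $j_\iota$ and a multiple $r_\iota\le2D_{b+2}$ of $D_b/L^2$.
\end{itemize}
There are $\tO(1)$ patterns. For a pattern, let $\pi'_i$ be the minimum of $\pi_i$ and the entries of row $i$ at good centers outside the buckets of $Z$. For a sample $j$ let $\pi''_j:=\min\{\pi'_j,\ \omega\min_\iota(d(j,j_\iota)+r_\iota)\}$.

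We form a new matrix with a column $(\iota,f)$ for each slot $\iota$ and each $f\in F_b\setminus G_b$, requiring $d(f,j_\iota)\le r_\iota$ if $j_\iota$ is specified. Sample $j$ has a row with entries $(1-1/e)a_{jf}$ and penalty $(1-1/e)\pi''_j$. Slot $\iota$ has a row with penalty $L\Gamma$, with entry $\sum_{\beta\mapsto\iota}a_{\beta f}$ in column $(\iota,f)$, and with entry $\infty$ in the columns of other slots.

We run Lemma~\ref{lem:lp} on this matrix with $K$ and every $V$ as above. When a process halts, we try all ways of choosing one column of its support for each slot. A choice gives a set $X$: add the chosen facilities to $G_b$, and remove from each $\beta\in Z$ the center that attains $a_{\beta f}$ for the facility $f$ of its slot, or $\pi'_\beta$ in the default case. The set enters the menu with mass $|X|$ and value $\tilde\psi_b(X)$, rounded up to a multiple of $\Gamma/L$.

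{\bf Assembling a solution:} We pick one entry from each menu so as to minimize the total value. The total mass must be at most $k$ if $\ell<\ell_0$, and at most $k-\ell/4$ otherwise. This is a dynamic program over $\tO(1)$ values. If $\ell\ge\ell_0$, we then round all the entries together, using the following lemma from Appendix~\ref{app:tools}.

\begin{lemma}\label{lem:joint}
Let $\ell\ge\ell_0$, and let the chosen entries have total mass $M$ and total value $V$. In time $\tO(k\ell)$ we find, w.h.p., sets $X_b\subseteq F_b$ with $\sum_b|X_b|\le M+\ell/8$ and $\sum_b\tilde\psi_b(X_b)\le(\alpha+O(\eps))V+O(\eps)\Gamma$.
\end{lemma}

In both cases we now have sets $X_b\subseteq F_b$. It remains to \emph{repair} their union so that it honors the penalties $\varphi$. A site $v\in N_D$ is \emph{dominated} if $\varphi(v)<5D$. We visit the undominated sites in order of increasing scale. We skip $v$ if some $s\in X_b\cap G_b$, for a band with $D\le D_{b+2}$, has $d(s,v)\le2D$. Otherwise we \emph{test} $v$: we add it as a center if it is farther than $4D$ from $\bigcup_bX_b$ and from all sites added so far. The assembly fails if no choice of entries is feasible, if some $|X_b\oplus G_b|$ exceeds $\ell L^2$, or as soon as the number of tests exceeds $\ell L^2$.

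{\bf Answering a query:} Let $\hat X$ be $\bigcup_bX_b$ with each $s\in X_b\cap G_b$ replaced by the current $\hat s$. Let $Y$ consist of $\hat X$, the added sites, and the points of $Q$ with $\varphi>\theta_{b^*}$. If the last assembly succeeded and $|Y|\le k$, the instance offers $Y$ with
\[
\val:=\sum_b\Big(\sum_{s\in G_b}\kappa_s+(1+2\eps)\tilde\psi_b(X_b)\Big)+\eps\Gamma .
\]
After each update we store the offer of least value, or $U$ itself if $|U|\le k$. A query returns the stored set.

The next two lemmas are proved in Appendix~\ref{app:approx}.

\begin{lemma}\label{lem:sound}
W.h.p., every offer satisfies $\cost_Q(Y)\le\val$.
\end{lemma}

\begin{lemma}\label{lem:complete}
W.h.p., whenever $|U|>k$, some instance makes an offer with $\val\le(\alpha+O(\eps))\opt(U)$.
\end{lemma}

\begin{lemma}\label{lem:time}
W.h.p., the amortized update time is $\tO(k)$.
\end{lemma}

Together with Lemma~\ref{lem:Q}, these lemmas give Theorem~\ref{thm:main} after rescaling $\eps$. Corollary~\ref{cor:proper} is proved in Appendix~\ref{app:proper}.

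\subsection{Proof of Lemma~\ref{lem:time}}

There are $\tO(1)$ instances, so it suffices to consider one. For each point of $Q$, of $S$ and of the nets, we store its distances to $S$ and to each net in balanced search trees. We also store the number of units within each scale of it. Each net has $\tO(k)$ sites, because after a refresh their balls are disjoint and nonempty. So a change to $Q$, to $S$ or to a net takes $\tO(k)$ time. With these structures, activity can be checked in $\tO(k)$ time.

A site is dropped only if a unit has left its ball since it was added. The balls of coexisting sites of one scale are disjoint. Hence each net changes $O(1)$ amortized times per change to $Q$, and all of the above takes $\tO(k)$ amortized time.

\begin{claim}\label{cl:band}
A rebuild of band $b$, together with all work on its menu until the next rebuild, takes $\tO(k\tau_b)$ time. The menu changes $\tO(1)$ times in this period.
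\end{claim}

\begin{proof}
Since $D_b\le\Lambda$, both $\ell$ and $w$ are $\tO(\tau_b)$. The stored distances give $P_b$, $G_b$ and the cells in $\tO(k)$ time.

The instance is active at the rebuild, so $\opt(U)\le2\cost_U(S)\le2c_0\Gamma+2\eps\opt(U)$, and thus $\opt(U)=O(\Gamma)$. By Theorem~\ref{thm:layers} there are $O(\Gamma/\rho)=\tO(\tau_b)$ hubs at the rebuild, and at most $\tau_b$ more are passed to the band later. Comparing a hub with all cells and samples takes $\tO(k)$ time.

By (G2), each cell has at most $w+1$ further candidates for $\hat s$. The cells occupy $\tO(k)$ distinct points in total, so these candidates are evaluated in $\tO(kw)$ time. The columns of $S_b$ take $\tO(k\ell)$ time, since only accessible pairs are read from the search trees.

Finally, there are $\tO(1)$ processes. Each has $\tO(\ell)$ rows and $\tO(k+\tau_b)$ columns, and halts at most once. As $\ell\le k$, each takes $\tO(k\tau_b)$ time, including the evaluation of its output.
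\end{proof}

An assembly takes $\tO(k\ell)=\tO(k\tau_b)$ time, for any $b$. The rounding is covered by Lemma~\ref{lem:joint}, and each test takes $\tO(k)$ time. The skipped sites are found in $\tO(k)$ time: a site $v\in N_D$ with $d(s,v)\le2D$ is the site of $N_D$ nearest to $s$, which we record at the rebuild.

Apart from the first one, every rebuild of band $b$ is triggered by a band $b'\le b$ that has seen more than $\tau_{b'}\ge\tau_b$ changes. So Claim~\ref{cl:band} and the assemblies cost $\tO(k)$ per change. An offer takes $\tO(k)$ time, and the lemma follows from Lemma~\ref{lem:Q}. The first rebuild is also covered, since it involves no more hubs or candidates than there have been updates, and an active instance with $|U|>k$ has seen at least $\ell$ updates. (We start the instances when $|U|$ first exceeds $k$.) \qed

\appendix

\section{Proof of Lemma~\ref{lem:round}}\label{app:round}

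The notation of this appendix is local to it.

\subsection{The Process}

The process runs in continuous time $t\ge0$. Let
\[
z:=e^{-t},\qquad h:=\frac{1-(1+z)e^{-z}}{z^2}=\int_0^1ve^{-zv}\,dv,\qquad u:=2-2e^{-z}-4zh .
\]
As $t$ grows, $h$ increases from $1-2/e$ towards $1/2$. At $t=0$ we have $1+u+2h=\alpha$. We have $e^zh=\sum_{i\ge0}z^i/(i+2)!\ge1/2$ and $du/dz=4h-2e^{-z}$, so $u\ge0$. With dots denoting derivatives in $t$, we have $\dot h=2h-e^{-z}$ and $\dot u=-z(4h-2e^{-z})$. Therefore
\begin{equation}\label{eq:ode}
\dot u-u=-2hz^2,\qquad 2\dot h-u-4h+2=4hz .
\end{equation}

Initially all pieces are \emph{alive} and only $*$ is open. For alive pieces $s,l$ let $a(s,l,r):=\min\{1,(1-d(s,l)/r)_+/h\}$. Let $r_l$ be the least $r$ with $g\sum_{s\text{ alive}}a(s,l,r)=1$, or $\infty$ if there is none. It is positive and does not decrease with time. Let $R_l$ be the supremum, over all times so far, of the minimum of $r_l$ and the distance from $l$ to the open facilities. Put $a_{sl}:=a(s,l,R_l)$. Then:
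\begin{itemize}
\item[(P1)] $g\sum_sa_{sl}\le1$. If the inequality is strict, an open facility lies within $R_l$ of $l$.
\item[(P2)] $R_l$ never decreases, and it is constant once an open facility lies within $R_l$ of $l$.
\item[(P3)] If $a_{sl}>0$ then $d(s,l)\le R_l(1-ha_{sl})$. If $a_{sl}<1$ then $d(s,l)\ge R_l(1-ha_{sl})$.
\item[(P4)] Every later value of $a_{sl}$ is at least the current value of $2ha_{sl}$. This follows from (P2) and $h\le1/2$.
\end{itemize}

Let $\out_s:=g\sum_la_{sl}$, and call $s$ \emph{heavy} if $\out_s>H:=3/(g\delta)$. Each alive piece $s$ undergoes three kinds of events.
\begin{itemize}
\item It \emph{fires} at rate $g$. It is opened, and each alive piece $l$ dies independently with probability $a_{sl}$. In particular $s$ dies.
\item It \emph{decays} at rate $1-g\sum_{s'}a_{s's}$. It dies without being opened.
\item It is \emph{inspected} at rate $3/\delta$. If it is heavy, it is \emph{forced}: it is opened and dies, and no other piece dies.
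\end{itemize}
We output the opened pieces once all pieces are dead.

Apart from forcing, each piece dies at rate exactly one. We simulate decays by thinning a clock of rate one, so there are $\tO(m/\delta)$ events w.h.p. For each $l$ we keep the distances to the alive pieces in a search tree with prefix sums, which yields $r_l$ in $\tO(1)$ time. It suffices to update $R_l$ just before and just after each event. So an event takes $\tO(m)$ time.

\subsection{The Number of Opened Pieces}

Fix $l$, and consider the first forced piece $s$ with $a_{sl}>0$. From then on $R_l$ is constant, so the values $a_{s'l}$ can only decrease. By (P1), the sum of $ga_{sl}$ over all forced $s$, each taken when $s$ is forced, is at most one. Summing over $l$ gives $\sum_{s\text{ forced}}g\out_s\le gm$. Hence at most $m/H=\delta gm/3$ pieces are forced. Heavy pieces are forced at rate $3/\delta$, so also
\begin{equation}\label{eq:heavy}
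\E\int\sum_{s\text{ heavy}}g\out_s\,dt\le\delta gm/3 .
\end{equation}

Consider the number of fired pieces plus $g$ times the number of alive pieces. It starts at $gm$, forcing decreases it, and firings and decays together have zero drift. A heavy firing raises it by at most one, and \eqref{eq:heavy} bounds the expected number of heavy firings. The other firings and the decays therefore have drift $\sum_{s\text{ heavy}}g(\out_s-1)$, whose expected integral is also bounded by \eqref{eq:heavy}. Their martingale part gains variance at a rate of at most $H+3$ times the alive mass. Its total variance is thus at most $(H+3)gm=O(m/\delta)$. Adding these contributions gives the stated bound on $\E(|X|-gm)_+$.

\subsection{The Connection Cost}

\begin{claim}\label{cl:set}
Let $N$ be a set of alive pieces of mass $\nu\le1$. The probability that no piece of $N$ is ever opened is at most $1-\nu+g^2\sum_{i\ne l\in N}(1-2ha_{il})$, where the sum is over ordered pairs and uses the current values of $h$ and $a$.
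\end{claim}

\begin{proof}
Freeze the numbers $1-2ha_{il}$. Let $\nu$ and the pair term $\Pi$ refer to the pieces of $N$ that are still alive. Let $\Psi:=1-\nu+\Pi\ge0$ until a piece of $N$ is opened, and $\Psi:=0$ afterwards.

A piece $l$ dies by a decay or by a firing outside $N$ at rate $1-g\sum_{i\in N}a_{il}\ge1-\nu$. By (P4), this rate is at most $1-\nu+g\sum_{i\ne l}(1-2ha_{il})$, with the frozen numbers. These events raise $1-\nu$ at a rate of at most $\nu(1-\nu)+\Pi$, and they lower $\Pi$ at a rate of at least $(1-\nu)\Pi$. Firings in $N$ contribute $-\nu(1-\nu+\Pi)$, and forcing does not raise $\Psi$. The total drift is at most zero. At the end, $\Psi$ is the indicator of failure.
\end{proof}

Fix a point $j$, and let $J$ be the alive pieces among the at most $1/g$ pieces that serve $j$ fractionally. Write $d_l:=d(j,l)$, $x:=g|J|$ and $A:=g\sum_{l\in J}d_l$. Let $b$ be the distance from $j$ to the open facilities. Until a piece of $J$ fires, define
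\[
\Phi:=(1-x)b+(1+u+2hx)A .
\]
Afterwards, let $\Phi$ be the conditional expectation of the final distance. Initially $\Phi$ is at most $\alpha$ times the fractional cost, and in the end it equals the final distance. Forcing does not raise $\Phi$, since a forced piece $l\in J$ makes $b\le d_l$. We show that the other events give $\Phi$ a drift of at most $gA$. This proves the lemma, because $\E\int A\,dt$ is at most the initial value of $A$.

\paragraph{Firings inside $J$.} For $r\ge0$, call $l\in J$ \emph{near} if $d_l\le r$ and \emph{far} otherwise. Let $x_0$ and $x_1$ be the near and the far mass, and let $P_l:=g\sum_{i\text{ near}}a_{il}\le x_0$. If $i\in J$ fires, the final distance is at most $d_i$. For each $r<d_i$, apply Claim~\ref{cl:set} to the near pieces that survive, and average over their independent survival. So these firings contribute at most $A-x\Phi-\mathcal G$ to the drift, where
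\[
\mathcal G:=\int_0^\infty g^2\sum_{i\text{ far}}\ \sum_{l\text{ near}}(1-a_{il})(1-x_0+2hP_l)\,dr .
\]

\paragraph{Other events.} For $\sigma\in[0,1]$ define
\[
T_l(\sigma):=\min\{b,\ d_l+R_l(1-h\sigma)\},\qquad W_l(\sigma):=(1+u)d_l+h(2-\sigma)(xd_l+A).
\]
Suppose $s\notin J$ fires and kills mass $x'$ of cost $A'$ in $J$, and let $b'\le b$ be the new value of $b$. Then $\Phi$ rises by at most
\[
x'b'-(1+u)A'-2h(x'A+xA')+2hx'A' .
\]
By (P3), $b'\le T_l(a_{sl})$ whenever $a_{sl}>0$. Independence and $a_{sl}a_{sl'}\le(a_{sl}^2+a_{sl'}^2)/2$ give $\E[x'A']\le g\sum_la_{sl}\big(a_{sl}(xd_l+A)/2+gd_l\big)$. So the expected rise is at most
\[
g\sum_{l\in J}a_{sl}\big(T_l(a_{sl})-W_l(a_{sl})+gd_l\big).
\]
By (P1), a decay of $l$ raises $\Phi$ by at most $g(T_l(0)-W_l(0)+gd_l)$. Let $\sigma_l$ maximize $T_l-W_l$, and evaluate $T_l$ and $W_l$ at $\sigma_l$ from now on. The events of this paragraph contribute at most
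\[
gA+g\sum_{l\in J}\Big(1-g\sum_{i\in J}a_{il}\Big)(T_l-W_l).
\]

\paragraph{The total drift.} We add $(\dot u+2\dot hx)A$ to the two contributions. We then use \eqref{eq:ode} and the bound $-x(1-x)b\le-(1-x)g\sum_lT_l$. With $D_{il}:=d_i+d_l$, the drift is at most
\[
gA-2h(x-z)^2A-3xA-\mathcal G+g^2\sum_{i,l\in J}\big((1-a_{il})T_l+a_{il}W_l+h\sigma_lD_{il}\big).
\]
Note that $3xA=g^2\sum_{i,l}(d_l+D_{il})$. Let $\chi(p):=p(1-h)/(1-hp)\le p$. By (P3), $(1-a_{il})R_l\le(1-\chi(a_{il}))D_{il}$. So it suffices to prove
\begin{equation}\label{eq:linear}
g^2\sum_{i,l\in J}\Big(a_{il}\big(ud_l+h(2-\sigma_l)(xd_l+A)\big)-(1-h\sigma_l)\chi(a_{il})D_{il}\Big)-\mathcal G\ \le\ 2h(x-z)^2A .
\end{equation}

For fixed $a_{il}$ and $\sigma_l$, the double sum and $A$ are linear in the distances. Writing $d_l=\int\mathbf 1[d_l>r]\,dr$, we may prove \eqref{eq:linear} for each $r$ separately. Then $d_l=1$ for far pieces, $d_l=0$ for near pieces, and $A=x_1$.

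Let $M(c):=\max_{p\in[0,1]}(pc-\chi(p))$. This function is increasing, convex and $1$-Lipschitz. We use $(1-h\sigma)\chi(p)\ge\chi(p)-h\sigma p$ and take the worst $\sigma_l\in\{0,1\}$. A far piece $l$ paired with a far or a near piece $i$ contributes at most $g^2E_1$ or $g^2E_0$, respectively, where
\[
E_1:=2M\big(\tfrac12(u+2h+2hx)\big),\qquad E_0:=M\big(u+h\max\{2(x+x_1),\,1+x+x_1\}\big).
\]
For a near piece $l$, the near pieces $i$ contribute $gh(2-\sigma_l)P_lx_1$ in total. We spread this evenly over the far pieces $i$ and include the term from $\mathcal G$. A far piece with $p=a_{il}$ then contributes $g^2$ times
\[
h(2p-\sigma_l)P_l+ph(2-\sigma_l)x_1-(1-h\sigma_l)\chi(p)-(1-p)(1-x_0).
\]
Since $(2p-\sigma_l)P_l\le p(2-\sigma_l)x_0$, this is at most
\[
E':=M\big(h(1+x)+1-x_0\big)-(1-x_0).
\]
Let $\zeta:=(x-z)_+$. After dividing by $x_1$, it remains to show that
\begin{equation}\label{eq:two}
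x_1E_1+x_0(E_0+E')\le2h\zeta^2 .
\end{equation}

\paragraph{Scalar estimates.} We need four facts:
\begin{gather*}
\text{(i)}\ \ 1/h\ge2+4z/3+z^2/3,\qquad\qquad\text{(ii)}\ \ u+hz+2h\le1,\\
\text{(iii)}\ \ M(1-h+h\tau)\le h\tau^2/2,\qquad\qquad\text{(iv)}\ \ M(1+h\tau)\le h(2+\tau)^2/8\qquad(\tau\ge0).
\end{gather*}
For (i), compare the power series of $(2+4z/3+z^2/3)e^zh$ with that of $e^z$. The first two coefficients agree, and the later ratios are at most $1/6+4/9+1/3<1$. For (ii), we have
\[
e^z(u+hz+2h-1)=\sum_{i\ge1}\frac{(i^2-2)z^i}{(i+2)!} .
\]
Divided by $z$, this is increasing in $z$, and it vanishes at $z=1$. Fact (iii) follows from $\chi(p)\ge(1-h)p(1+hp)$, and (iv) follows from $p-\chi(p)\le2hp(1-p)$.

By (i) and (ii), $u+2h+2hx\le1+hz+2h\zeta\le2(1-h+h\zeta)$. So $E_1\le h\zeta^2$ by (iii). For fixed $x$, the sum $E_0+E'$ is convex in $x_1$, and we bound it at the two ends.

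Let $x_1=0$. By (ii) and (iii), $E_0=M(u+h+hx)\le h\zeta^2/2$. Also $E'=M\big(2h+(1-h)(1-x)\big)-(1-x)\le M(2h)-h(1-x)$. By (i), $2h\le1-h+h(1-z)$. So $M(2h)\le h(1-z)^2/2\le h(1-x)+h\zeta^2$, using $1-z\le(1-x)+\zeta$. Thus $E_0+E'\le\frac32h\zeta^2$.

Let $x_1=x$. The argument of $E_0$ is at most $u+2h+2hx\le1+h(z+2\zeta)$. By (iv) and (i),
\[
\frac{E_0+E'}{h}\le\frac{(2+z+2\zeta)^2+(3+z+\zeta)^2}{8}-\frac1h\le-\frac38-\frac{z+z^2}{12}+\frac{7+3z}{4}\,\zeta+\frac58\,\zeta^2\le4\zeta^2 .
\]
The last step holds because the discriminant condition reads $24z\le32+9z^2$.

With $v:=x_1/x$, the left side of \eqref{eq:two} is therefore at most
\[
h\zeta^2\Big(v+(1-v)\big(4v+\tfrac32(1-v)\big)\Big)=h\zeta^2\big(\tfrac32+2v-\tfrac52v^2\big)\le1.9\,h\zeta^2 .
\]
This proves \eqref{eq:two}. \qed

\section{Proofs of Lemmas~\ref{lem:Q},~\ref{lem:lp} and~\ref{lem:joint}}\label{app:tools}

\subsection{Proof of Lemma~\ref{lem:Q}}

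Let $m_0=O(k\log n)$ be large enough. When layer $i$ is created, we cut its parts into $\tO(k)$ groups of size at most $\max\{1,n_i/m_0\}$, and we order each group at random. All members of a group are represented by its first surviving member. Points of the last layer represent themselves.

The deletions are independent of these orders. So the representative of a group is replaced $O(\log n)$ times w.h.p., and the number of changes is $\tO(1)$ per created point.

At a fixed time, the representatives are independent and uniform in their groups. For fixed $X$, a group $G$ contributes to $\cost_Q(X)-\cost_U(X)$ a term of mean zero and range $2\nu_i|G|$, and a singleton contributes nothing. The squared ranges in layer $i$ sum to at most $4\nu_i^2n_i^2/m_0$. By Hoeffding's inequality, the layer deviates by more than $\eps'\nu_in_i$ with probability at most $2\exp(-\eps'^2m_0/2)$. We take a union bound over all $n^{O(k)}$ choices of $X$, time and layer. Theorem~\ref{thm:layers} then gives the lemma for a suitable $\eps'=\Theta(\eps)$. \qed

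\subsection{Proof of Lemma~\ref{lem:lp}}

If $K=0$, we test the empty set directly. Otherwise we add a dummy column with infinite entries. Let $\sigma:=\eta P$, $E:=\sigma p$ and $T:=\eta^{-2}$. We keep values $v_i$, initially zero, and write $|v|:=\sum_iv_i$ and $\mathrm{gain}(f):=\sum_i(v_i-a_{if})_+$.

The process has $T$ rounds. At the start of a round, each row with $v_i<\pi_i$ is raised by $\sigma$, and each other row is \emph{penalized}. The round then makes $K$ \emph{picks}, with repetition allowed. A pick chooses a column with
\[
K\cdot\mathrm{gain}(f)\ge|v|-V-2E .
\]
Every row with $v_i>a_{if}$ is assigned to $f$ and lowered by $\sigma$. If no suitable column is found, the process waits for new columns. The output consists of the counts of picks and assignments, divided by $T$.

We find columns by a scan that advances only when a column fails the test. The scan restarts at each new round, and whenever $|v|$ has dropped by $E$ since the last restart. The total drop is at most $TE$, so there are at most $2T$ restarts. This gives the time bound.

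Gains do not rise within a round. So while the process waits, every column has $K\cdot\mathrm{gain}(f)<|v|-V-E$. On the other hand $v_i<\pi_i+\sigma$, so a set of at most $K$ columns of cost at most $V$ would give $|v|\le V+E+K\max_f\mathrm{gain}(f)$. Hence no such set exists while the process waits.

Let $v^r$ denote the values after round $r$. Match each lowering from a value $v_i$ with an earlier raise to that value. This shows that the values before all lowerings, plus the penalties of all penalized rows, sum to at most $\sum_r(|v^{r-1}|+E)$. The cost of the assignments is the sum of the values before the lowerings, minus the gains of the picks. The gains in round $r$ add up to at least $|v^r|-V-2E$. So the assignments and penalties cost at most $T(V+3E)$. Finally, at most $2/\eta$ raises of a row are unmatched. They leave a fraction of at most $2\eta$ of the row unassigned, which adds at most $2E$ to the cost. \qed

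\subsection{Proof of Lemma~\ref{lem:joint}}

The chosen entries have total cost at most $V+\eps\Gamma$, and their masses are multiples of $g=\eta^2$. In each band we first open all locations of mass at least one. These include all but $\tO(\ell)$ good centers, and the remaining mass consists of $m=\tO(\ell)$ pieces. The remaining clients are the samples and the unopened good centers, and there are $\tO(\ell)$ of them.

Let $\varphi_b$ be the minimum of $\varphi$, $5D_{b+2}$, and the distance to the locations just opened in band $b$. We evaluate it at all pieces and clients in $\tO(k\ell)$ time. Form the disjoint union of the pieces and clients of all bands, and add a point $*$ at distance $\varphi_b(x)$ from each point $x$ of band $b$. Within a band, use the distance $\min\{d(x,x'),\varphi_b(x)+\varphi_b(x')\}$. Between bands, use the path through $*$. This is a metric because $\varphi_b$ is $1$-Lipschitz. With $*$ open, the $k$-median cost in it is $\sum_b\tilde\psi_b$.

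Suppose that $\ell$ exceeds a suitable power of $L$. Then Lemma~\ref{lem:round} with $1/\delta=\tO(1)$ has expected surplus at most $\eps\ell/32$. By Markov's inequality, with probability at least $\eps/4$ the surplus is at most $\ell/8$ and the cost is at most $1+\eps$ times its expectation. We repeat $O(\log n)$ times and keep the cheapest outcome with surplus at most $\ell/8$.

Otherwise there are only $\tO(1)$ pieces and clients. In band $b$, we round the client weights up to multiples of a unit $\Gamma/(D_bN)$, split the clients accordingly, and multiply the distances by this unit. We then round all distances between distinct points up to positive multiples of $\Gamma/N^3$. For a large enough $N=\tO(1)$, this changes all costs by at most $\eps\Gamma$ and gives an unweighted rational metric of size $\tO(1)$. We apply Theorem~\ref{thm:oai} with $*$ as one more facility. Besides $*$, it opens at most $gm+c+2\le gm+\ell/8$ facilities. \qed

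\section{Proofs of Lemma~\ref{lem:sound} and Lemma~\ref{lem:complete}}\label{app:approx}

\subsection{Proof of Lemma~\ref{lem:sound}}

Consider band $b$. A cell with $s\in X_b$ costs at most $\kappa_s$ under $\hat X$. Loose units and other good centers are farther than $R$ from $s$. So by \eqref{eq:refine}, replacing $s$ by $\hat s$ raises their distances by a factor of at most $1+\eps$. A closed center has $d^\varphi(s,X_b)\ge\eps R/2$, and so $\gamma\le\eps w_sd^\varphi(s,X_b)$. Using (G4), we obtain
\[
\sum_{j\in P_b}d^\varphi(j,\hat X)\le\sum_{s\in G_b}\kappa_s+(1+2\eps)\psi_b(X_b).
\]
At most $\tau_b$ current units of band $b$ are missing from $P_b$, and they add at most $\tau_bD_{b+2}=O(\Gamma/L)$. With \eqref{eq:sample}, this gives
\begin{equation}\label{eq:pen}
\sum_{j\in Q,\ j\text{ in a band}}d^\varphi(j,\hat X)\le\val .
\end{equation}

The units outside the bands are centers of $Y$. So it remains to show that $d(x,Y)\le\varphi(x)$ for all $x$. Let $\varphi(x)=d(x,v)+5D$ with $v\in N_D$. Then $v$ is undominated, so after the repair it is within $4D$ of a center. If that center is some $s\in G_b$, then $D_b/2\le\varphi(s)\le9D$, and so $d(s,\hat s)\le D$. Hence $d(v,Y)\le5D$, as required. \qed

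\subsection{Proof of Lemma~\ref{lem:complete}}

Fix a time with $|U|>k$. Let $\Gamma$ be the power of two with $\Gamma/2<\opt(U)\le\Gamma$. Start from an optimal solution with exactly $k$ centers. Repeatedly remove the center whose removal raises $\cost_Q$ least, as long as the total increase stays at most $\eps\Gamma$. Let $O$ be the resulting set, and let $\ell$ be the power of two with $\ell\le k-|O|+1<2\ell$.

The successive increases do not decrease, so any further removal would cost more than $\lambda$. Writing $n_o$ for the cluster size of $o\in O$, we have
\begin{equation}\label{eq:O}
\cost_Q(O)\le\opt(U)+2\eps\Gamma\le2\Gamma,\qquad k-2\ell<|O|\le k-\ell+1,\qquad n_o\sep_O(o)\ge\lambda .
\end{equation}
We show that each instance with parameters $(\Gamma,\ell)$ makes the required offer with probability at least $1/4$, over its own random choices. The lemma then follows from the $O(\log n)$ repetitions.

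\begin{claim}
For suitable $c_0$ and $c_1$, the instance is active.
\end{claim}

\begin{proof}
We have $\cost_Q(S)=O(\Gamma)$. If $|O|=1$, then $k\le2\ell$ and we are done. Otherwise, for all but $O(\ell)$ centers $o\in O$, the sum of $d(j,O)+d(j,S)$ over the cluster of $o$ is at most $\lambda/100$. By \eqref{eq:O}, such an $o$ has some $s\in S$ within $\sep_O(o)/100$.

The open balls of radius $\sep_O(o)/2$ are disjoint, and $|S|<|O|+2\ell$. So for all but $O(\ell)$ of these $o$, the center $s$ is the only point of $S$ in the ball, and $\sep_S(s)\ge0.49\sep_O(o)$. Moreover, $96\%$ of the cluster of $o$ has $d(j,O)+d(j,S)\le\sep_O(o)/4$ and so lies in the cluster of $s$. Thus $k-O(\ell)$ centers of $S$ are not cheap.
\end{proof}

\paragraph{Properties of the nets.} Call a site $v\in N_D$ \emph{stale} if $B(v,D)$ now holds fewer than $\Lambda/(4D)$ units. Such a ball has lost $\Lambda/(4D)$ units since the last refresh. By Invariant~\ref{inv}, there are $O(\ell/L)$ stale sites per scale, and hence at most $\ell/(50\ell_0)$ in total. Every unit present at the last refresh of $N_\Lambda$ has $\varphi\le9\Lambda\le\theta_{b^*}$. So at most $\ell/(50\ell_0)$ units lie outside the bands.

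Call a unit \emph{stable for $b$} if it has been present ever since the last rebuild of band $\max\{b-2,0\}$. Only $O(\tau_b)$ units present at some time since then are not stable. We claim that
\begin{equation}\label{eq:dens}
\text{if }\varphi(x)>D_b/2,\text{ then }B(x,D_b/64)\text{ holds at most }w/2\text{ stable units.}
\end{equation}
This is trivial for $b=0$, where $w/2>n$. Otherwise let $D=D_b/32$, so that $w/2=\Lambda/D$. If \eqref{eq:dens} failed, then at the last refresh of $N_D$ a unit in that ball had $\Lambda/D$ units within distance $D$. This unit is within $4D$ of $N_D$, so $\varphi(x)<10D$, a contradiction.

\paragraph{Cutting $O$ into bands.} Let $O_b$ be the set of centers of $O$ in band $b$. For $j\in Q$, let $\cut(j)$ be the sum of the thresholds $\theta_b$, $-1\le b\le b^*$, with $|\theta_b-\varphi(j)|\le3d(j,O)$. The function $\varphi$ does not depend on the shift, and the thresholds have density at most $1/(\theta\ln W)$ at $\theta$. So $\E\cut(j)\le6\eps\,d(j,O)$. With probability at least $1/2$ we have $\sum_j\cut(j)\le24\eps\Gamma$, and we assume this from now on.

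Suppose that $d(j,o)\le3d(j,O)$ and that exactly one of $j$ and $o$ lies in band $b$. Then a threshold $\theta\ge D_b$ lies between $\varphi(j)$ and $\varphi(o)$. Since $\varphi$ is $1$-Lipschitz,
\begin{equation}\label{eq:cut}
\cut(j)\ge D_b\qquad\text{and}\qquad\varphi(j)\le d(j,o)+\cut(j).
\end{equation}
For $j\in P_b$, let $q(j):=d(j,O)+\cut(j)$ if $j$ is still in $Q$, and $q(j):=\varphi(j)$ otherwise. Then
\begin{equation}\label{eq:q}
d^\varphi(j,O_b)\le q(j),\qquad \sum_b\sum_{j\in P_b}q(j)\le\opt(U)+O(\eps)\Gamma .
\end{equation}

For $r\le D_b/64$, call a unit \emph{$r$-regular} if it is stable for $b$, lies within $r$ of both $O$ and $S_b$, and has $\cut(j)<D_b$. The instance was active when $S_b$ was recorded. So among the units present now or at that time, only $O(\Gamma/r)$ are not $r$-regular. By \eqref{eq:cut}, a regular unit lies in band $b$ if and only if its center in $O$ does.

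Call $o\in O_b$ \emph{matched} if it is within $\eps R$ of a center of $G_b$.

\begin{claim}\label{cl:match}
All but $O(\ell)$ centers of $O_b$ are matched, and all but $O(\ell)$ centers of $G_b$ are within $\eps R$ of $O_b$. Band $b$ has $O(\Gamma/D_b)$ loose units.
\end{claim}

\begin{proof}
Let $r:=\gamma/(3w)=\Theta(D_b)$, and let ``regular'' mean $r$-regular. We discard three groups of centers of $O_b$, each of size $O(\ell)$.

First, discard $o$ if its Voronoi region with respect to $O$ contains at least $\gamma/(2R)=\eps^2t/4$ irregular units. For the remaining centers, \eqref{eq:dens} gives $n_o\le w$, and so $\sep_O(o)\ge100R$.

Second, discard $o$ if $n_o<2t$. In that case $\sep_O(o)>4D_{b+2}$. Let $v\in N_D$ attain $\varphi(o)\le D_{b+2}$. The ball $B(v,D)$ lies in the Voronoi region of $o$, and $\Lambda/(4D)\ge2t$. So $v$ is stale, and different centers $o$ give different sites $v$.

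A remaining center $o$ has at least $t$ regular units. Hence some $s\in S_b$ has $d(o,s)\le2r$, and $B(s,R)$ lies in the Voronoi region of $o$. Conditions (G2) and (G3) follow. So does (G4), since the cost is at most $3r\cdot w/2+R\cdot\gamma/(2R)=\gamma$.

Third, discard $o$ if $s$ violates (G1). Such an $s$ is cheap or had a cluster of at least $\lambda/(40R)=2.5w$ units. By \eqref{eq:dens}, at least $2w$ of these are irregular. So there are $O(\ell)$ such $s$.

Every remaining $o$ is matched, and its regular units lie in a cell. A loose unit is therefore irregular, or is one of the at most $w/2$ regular units of a discarded center. This gives the bound on loose units.

Finally, by (G3) and (G4), at least $t/2$ units of each cell are within $\eps^2R$ of its center $s$. If $d(s,O_b)>\eps R$, all of them are irregular. So this happens for $O(\ell)$ cells.
\end{proof}

\paragraph{A comparison solution for each band.} Map $o\in O_b$ to its good center if it is matched. Otherwise map it to itself if it is a hub, and else to its nearest center in $S_b$, which is within $\rho$. The image $X_b^*$ lies in $F_b$ and has $|X_b^*|\le|O_b|$. By Claim~\ref{cl:match}, $|X_b^*\oplus G_b|\le c_2\ell$ for a suitable constant $c_2$.

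Let $\psi_b^*$ be $\psi_b(X_b^*)$ with each closed center restricted to its penalty and to the facilities of $X_b^*$ that are accessible from it. Let $\tilde\psi_b^*$ be the sampled version.

\begin{claim}\label{cl:compare}
$\sum_b\big(\sum_{s\in G_b}\kappa_s+\tilde\psi_b^*\big)\le\opt(U)+O(\eps)\Gamma$.
\end{claim}

\begin{proof}
By \eqref{eq:sample}, it suffices to consider $\psi_b^*$. We compare each part of the cost with \eqref{eq:q}.

\emph{Loose units.} A loose unit $j$ is farther than $R$ from $G_b$, so $d^\varphi(j,X_b^*)\le(1+2\eps)q(j)+\rho$. The terms $\rho$ add up to $O(\Gamma/L)$ per band.

\emph{Open cells.} Let $s\in X_b^*\cap G_b$, and let $o\in O_b$ be within $\eps R$ of $s$. If no other center of $O_b$ is within $3R$ of $s$, then $d(j,o)=d^\varphi(j,O_b)$ for all $j\in C_s$. In that case $\kappa_s\le\sum_{j\in C_s}q(j)$.

Otherwise there is a second center $o'$ with $\sep_O(o')\le4R$, and so $n_{o'}\ge25w$. By \eqref{eq:dens}, at least $20w$ units of its cluster are unstable or farther than $D_b/64$ from $o'$. We charge $\kappa_s\le wR$ to these units. By (G1), different cells give different centers $o'$. The charges in band $b$ total at most $O(\tau_bR)=O(\Gamma/L)$ plus $\eps$ times the cost of the clusters of $O_b$.

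\emph{Closed cells.} Let $s\in G_b\setminus X_b^*$, and let $j\in C_s$ minimize $v:=q(j)+3d(j,s)$. Then $w_sv\le\sum_{j'\in C_s}q(j')+3\gamma$. Also $v\ge d^\varphi(s,O_b)\ge\eps R$, so $\gamma\le\eps w_sv/2$. We show that $s$ can be served at distance at most $(1+\eps)v+2\rho$. The cell then costs at most $(1+O(\eps))\sum_{j'\in C_s}q(j')+2w\rho$, including $\kappa_s$. The last terms add up to $O(\ell w\rho)=O(\Gamma/L)$ per band.

If $\varphi(s)\le v$, the penalty suffices. Otherwise $q(j)<\varphi(j)$. So $j$ is still in $Q$, and by \eqref{eq:cut} its nearest center $o\in O$ lies in $O_b$. We have $d(s,o)\le v<\varphi(s)$. If $o$ is mapped to itself as a hub, we use it.

Otherwise $o$ is mapped to some $s'\in S_b\setminus\{s\}$ within $\eps R$ of $o$. By (G1), $d(s,o)>9R$, and so $d(s,s')\le(1+\eps)d(s,o)\le2D_{b+2}$. If $s'$ is accessible from $s$, we use it.

If it is not, then there are $\ell L^2-1$ other accessible centers of $S_b$ within distance $d(s,s')$ of $s$. All but $c_1\ell$ of them were not cheap, and so had clusters of at least $\lambda/(8D_{b+2})=t$ units. Call a unit \emph{bad} if it is not $\rho$-regular or if its center in $O$ is an unmatched center of $O_b$. By \eqref{eq:dens} and Claim~\ref{cl:match}, there are $O(\Gamma/\rho+\ell w)=O(\ell Lt)$ bad units. So one of these accessible centers, say $s''$, has a unit that is not bad. The center $o''\in O$ of that unit is within $2\rho$ of $s''$.

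If $o''\in O_b$, then $o''$ is matched, and by (G1) it is matched to $s''$. So $s''\in X_b^*$, and we use it. If $o''\notin O_b$, note that $d(j,O)\ge8R$ and therefore $d(j,o'')\le3d(j,O)$. By \eqref{eq:cut},
\[
\varphi(s)\le d(j,s)+d(j,o'')+\cut(j)\le2d(j,s)+(1+\eps)d(s,o)+2\rho+\cut(j)\le(1+\eps)v+2\rho,
\]
and the penalty suffices.
\end{proof}

\paragraph{The menus contain good entries.} Call a good center \emph{relevant} if $X_b^*$ closes it, or if it serves a sample or a closed center in $\tilde\psi_b^*$. There are at most $2\ell L^8$ relevant centers per band, and they do not depend on the hashing. With probability at least $7/8$, the number of colliding pairs of relevant centers, over all bands, is at most $8\ell/L$. We assume this. In particular there is no collision if $\ell<\ell_0$.

Let $\ell\ge\ell_0$. Take as columns $X_b^*\setminus G_b$, the open relevant centers, and the keep columns of the buckets without a relevant center. These columns cost at most $\tilde\psi_b^*$. Their number is at most $p_b+|X_b^*|-|G_b|$ plus the number of colliding pairs. By Lemma~\ref{lem:lp}, the process for the next larger $K$ and $V$ on our grids has halted. So the menus contain entries of total value at most $\sum_b\tilde\psi_b^*+\eps\Gamma$ and total mass at most
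\[
|O|+(b^*+9)\ell/L\le k-\ell/4 .
\]

Let $\ell<\ell_0$. Consider the pattern with one slot $\iota$ for each $f_\iota\in X_b^*\setminus G_b$. Let $Z$ consist of the buckets of the closed centers. Map such a bucket to $\iota$ if $f_\iota$ serves its closed center, and to ``default'' otherwise. If $f_\iota$ serves a sample, let $j_\iota$ be the nearest one, and let $r_\iota$ be $d(j_\iota,f_\iota)$ rounded up.

Write $\tilde\psi_b^*=A_0+A_1+A_2$, for the closed centers that are served by default, the closed centers that are served by slots, and the samples. As there are no collisions, the default buckets cost at most $A_0$. A sample $j$ served by $f_\iota$ has $d(j,j_\iota)+r_\iota\le3d(j,f_\iota)+D_b/L^2$, and any other sample pays at least $\pi'_j$. Hence
\[
\sum_j\pi''_j\le3A_2+\Gamma/L .
\]
The columns $(\iota,f_\iota)$ cost at most $A_1+(1-1/e)A_2$. So some process has halted with a solution $(x,y)$ of at most this cost plus $2\Gamma/L$.

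The row of a slot has penalty $L\Gamma$, so all but a fraction $5/L$ of it is assigned. Since $\sum y\le K=O(1)$, these assignments account for all but $O(1/L)$ of the mass of $y$. Discarding the rest costs $O(\Gamma/L)$.

Now draw one column for each slot, independently and in proportion to the assignment of its row. Whatever the draw, sample $j$ pays at most $\pi''_j$. A set of columns of mass $\mu$ is hit with probability at least $1-e^{-\mu}\ge(1-1/e)\min\{1,\mu\}$. So in expectation, $j$ pays at most $\pi''_j/e$ plus the fractional cost of its row, which already carries the factor $1-1/e$. Some choice therefore gives a set $X$ with $|X|\le|X_b^*|$ and
\[
\tilde\psi_b(X)\le A_0+A_1+(1-1/e)A_2+3A_2/e+O(\Gamma/L)\le\alpha\tilde\psi_b^*+O(\Gamma/L).
\]
These entries have total mass at most $|O|\le k$.

\paragraph{The assembly succeeds.} The menus and nets have not changed since the last assembly. So in both cases it found sets $X_b$ with
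\[
\sum_b\tilde\psi_b(X_b)\le(\alpha+O(\eps))\sum_b\tilde\psi_b^*+O(\eps)\Gamma,
\]
using Lemma~\ref{lem:joint} if $\ell\ge\ell_0$. Their total size is at most $k$ if $\ell<\ell_0$, and at most $k-\ell/8$ otherwise. By Claim~\ref{cl:compare} and $\Gamma<2\opt(U)$,
\[
\val\le(\alpha+O(\eps))\opt(U)\le2\Gamma .
\]
It remains to check that the offer is made.

Each closed center contributes at least $t\eps R/2=\Omega(\lambda)$ to $\tilde\psi_b$, so $O(\ell)$ centers are closed. Every menu entry has mass at most $|G_b|+\ell L$. Thus $\sum_b|X_b\oplus G_b|\le(b^*+1)\ell L+O(\ell)\le\ell L^2$.

Next, let $v\in N_D$ be a tested site that is not stale. It is undominated, so the at least $\Lambda/(4D)$ units in $B(v,D)$ have $4D\le\varphi\le6D$. They lie in at most two bands $b$, each with $D\le D_{b+2}$ and $R\le D$. None of them is in an open cell, since otherwise $v$ would have been skipped. So each is loose, in a closed cell, or missing from $P_b$, and there are $O(\Gamma/D)$ such units. The balls of one scale are disjoint. Hence there are $O(\ell)$ tests per scale, and at most $\ell L^2$ in total.

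Finally, the balls $B(v,D)$ of the added sites are pairwise disjoint, even across scales. Each unit $j$ in such a ball has $d^\varphi(j,\hat X)\ge2D$. Indeed, $\varphi(j)\ge4D$ and $d(j,\bigcup_bX_b)>3D$, while any $\hat s$ within $2D$ of $j$ is within $D$ of $s$. So each added site that is not stale contributes at least $\Lambda/2$ to \eqref{eq:pen}. There are at most $4\Gamma/\Lambda=\ell/(50\ell_0)$ such sites.

Together with the stale sites and the units outside the bands, $Y$ has at most $3\ell/(50\ell_0)$ centers beyond $\hat X$. This number is less than one if $\ell<\ell_0$, and at most $\ell/8$ otherwise. Hence $|Y|\le k$. \qed

\section{Proof of Corollary~\ref{cor:proper}}\label{app:proper}

The points of $Q$ belong to the current set $U$. We replace each center $y\in Y$ by a point of $Q$ at distance at most $(1+O(\eps))d(y,Q)$ from $y$. A unit $j$ served by $y$ has $d(y,Q)\le d(j,y)$. So $\cost_Q$ grows by a factor of at most $2+O(\eps)$, and Lemma~\ref{lem:Q} gives the ratio $2\alpha+O(\eps)$.

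To find these points, we keep heaps of distances to $Q$ for the centers of each $S_b$, and for the $\tO(\ell)$ other centers created by each assembly. The sets $S_b$ change no more than $S$ does, so this takes $\tO(k)$ amortized time. The heaps handle all centers except those of the form $\hat s$.

If $d(s,Q)>R$, then by \eqref{eq:refine} the point of $Q$ nearest to $s$ is good enough for $\hat s$. Otherwise the point of $Q$ nearest to $\hat s$ lies in $B(s,2R)$, and we search this ball. By (G1) these balls are disjoint within a band, so all the searches take $\tO(k)$ time per update. \qed

\end{document}
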